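\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Hy}{{\bf H}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\title{Isometric embeddings in the large of surfaces whose curvature changes sign.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real analytic simple metric on a closed disc has an analytic
isometric embedding in $\R^3$. There is no restriction on the size of the disc, or on
the sign or the zeros of the Gauss curvature. The same holds for every compact part of
a complete simply connected analytic surface without conjugate points. Then we study
the role of the topology. We show that the disc and the annulus are the only compact
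surfaces with boundary on which every smooth metric of negative curvature has a smooth
isometric immersion in $\R^3$.
\end{abstract}

\section{The main theorems.}

Let $I$ be an interval $[0,l]$ or a circle $\R/l\Z$, and let $\beta(y)>0$ on $I$.
Consider the domain
\begin{equation}\label{eq:1.1}
\Omega=\{(x,y):\ y\in I,\ 0\leq x\leq\beta(y)\}
\end{equation}
with a Riemannian metric
\begin{equation}\label{eq:1.2}
g=dx^2+B^2(x,y)\,dy^2,\qquad B>0,\quad B(0,y)=1.
\end{equation}
Thus $\Omega$ is swept out by geodesics that leave the curve $x=0$ orthogonally and
stop before they focus. The Gauss curvature is $K=-B_{xx}/B$. We call $(\Omega,g)$ a
geodesic strip if $I$ is an interval and a geodesic ring if $I$ is a circle.

A function or a metric on a compact domain is called analytic (smooth) if it extends
to a real analytic ($C^\infty$) one on a neighborhood. A map $X$ into $\R^3$ is an
isometric immersion if $dX\cdot dX=g$. It is an embedding if it is also one-to-one.

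\begin{theorem}\label{theo:1.1}
Let $\beta$ and $B$ be analytic. If $\Omega$ is a strip, then $g$ has an analytic
isometric embedding in $\R^3$. If $\Omega$ is a ring, then $g$ has an analytic
isometric immersion in $\R^3$.
\end{theorem}

A metric on a closed disc $D$ is simple if $\partial D$ is strictly convex and, for
every $p\in D$, the map $\exp_p$ is a diffeomorphism of its domain onto $D$
(cf.\ [PSU], \S3.8).

\begin{theorem}\label{theo:1.2}
a) Every analytic simple metric on a closed disc has an analytic isometric embedding
in $\R^3$.

b) Let $M$ be a complete connected analytic surface, let $p\in M$, and let
$Q\subset M$ be a compact set disjoint from $p$ and from the cut locus of $p$. Then a
neighborhood of $Q$ has an analytic isometric immersion in $\R^3$. It has an analytic
isometric embedding if $Q$ also misses one maximal minimizing geodesic issuing from $p$.

c) Every compact domain in a complete simply connected analytic surface without
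conjugate points has an analytic isometric embedding in $\R^3$.
\end{theorem}

The Janet--Cartan theorem embeds only a sufficiently small neighborhood of a point of
an analytic surface (cf.\ [HH]). The classical existence theorems for domains of
prescribed size assume that $K$ has one sign. For $K>0$ there is the solution of the
Weyl problem by Nirenberg and Pogorelov (cf.\ [HH]). For $K<0$ Poznyak [P1] immersed
every geodesic disc of a complete simply connected surface (see [Tu] for results with
$K\leq0$).

When $K$ changes sign the equations are of mixed type. For smooth metrics, under
conditions on the zeros of $K$, embeddings have been constructed near a point
([L], [HK]) and in a thin neighborhood of a closed curve ([D], [C]). A special class of
metrics on the torus is studied in [HL]. The general theorems in the large use the
target $\R^4$ ([P2], [O2]). As far as we know, the existence of a realization in
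$\R^3$ of an arbitrary simple analytic disc was open, even if self-intersections are
allowed. (We have not been able to consult the short note [Kr].)

Neither hypothesis of Theorem \ref{theo:1.2} a) can be omitted. There are analytic
metrics on the disc with no $C^2$ isometric immersion in $\R^3$ (cf.\ [GR], [HH]).
There is also a smooth metric with no smooth isometric immersion near a certain point
[O1], and small geodesic discs are always simple.

The next theorem shows that the topology matters as well. It determines the surfaces
to which Poznyak's theorem extends.

\begin{theorem}\label{theo:1.3}
Let $S$ be a compact connected surface with nonempty boundary.

a) If $S$ is a disc or an annulus, then every smooth metric with $K<0$ on $S$ has a
smooth isometric immersion in $\R^3$. For the disc it can be chosen to be an embedding.

b) Every other $S$ carries a metric with $K=-1$ and strictly convex boundary that has
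no smooth isometric immersion in $\R^3$.
\end{theorem}

We prove Theorem \ref{theo:1.1} by rolling $\Omega$ into a tube of radius $O(\e)$, so
that the geodesics $y=\mbox{const}$ become almost straight. For $K<0$ this choice of a
small parameter goes back to Poznyak [P1]. We show in \S2 that in the analytic case it
works whatever the type of the equations. In \S3 we close the tube, or remove its
self-intersections. Theorems \ref{theo:1.2} and \ref{theo:1.3} a) are deduced in \S4,
and Theorem \ref{theo:1.3} b) is proved in \S5.

\section{The Gauss--Codazzi equations with a small parameter.}

Let $X$ be an isometric immersion of (\ref{eq:1.2}). Put $e_1=X_x$, $e_2=X_y/B$,
$N=e_1\times e_2$, and write the second fundamental form as
\begin{equation}\label{eq:2.1}
II=a\,dx^2+2Bc\,dx\,dy+Bh\,dy^2.
\end{equation}
Then
\begin{equation}\label{eq:2.2}
\begin{aligned}
e_{1x}&=aN, & e_{1y}&=B_xe_2+BcN,\\
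e_{2x}&=cN, & e_{2y}&=-B_xe_1+hN,\\
N_x&=-ae_1-ce_2,\qquad & N_y&=-Bce_1-he_2.
\end{aligned}
\end{equation}
The compatibility conditions of (\ref{eq:2.2}) are
\begin{equation}\label{eq:2.3}
ah=Bc^2-B_{xx},\qquad (B^2c)_x=Ba_y,\qquad h_x=c_y+B_xa.
\end{equation}
Conversely, by Bonnet's theorem, a solution of (\ref{eq:2.3}) on a simply connected
domain determines an isometric immersion. It is unique once $X$ and the frame are given
at one point, and it is analytic (smooth) if $B,a,c,h$ are.

Let $\e>0$ and set $h=H/\e$, $m=B^2c$. The first equation in (\ref{eq:2.3}) gives
\begin{equation}\label{eq:2.4}
a=\e q,\qquad q=\frac{m^2B^{-3}-B_{xx}}{H}.
\end{equation}
The other two become a quasilinear system for $U=(m,H)$:
\begin{equation}\label{eq:2.5}
m_x=\e B\,q_y,\qquad H_x=\e\,(mB^{-2})_y+\e^2B_xq.
\end{equation}
Every term on the right carries a factor $\e$. We prescribe $U(0,y)=U^0(y)$, where
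\begin{equation}\label{eq:2.6}
U^0=(0,\,e^{\Lambda y})\quad\mbox{for a strip},
\end{equation}
\begin{equation}\label{eq:2.7}
U^0=(-\psi',\,\cos\psi),\quad \psi(y)=\arcsin\big(\e B_x(0,y)\big),
\quad\mbox{for a ring}.
\end{equation}
The constant $\Lambda$ does not depend on $\e$ and will be fixed in \S3.

\begin{pro}\label{pro:2.1}
Let $\beta$ and $B$ be analytic. For all small $\e$ this Cauchy problem has an analytic
solution on a neighborhood $\Omega'$ of $\Omega$, and
\begin{equation}\label{eq:2.8}
\|U-U^0\|_{C^2(\Omega')}\leq C\e.
\end{equation}
Here $\Omega'$ and $C$ are independent of $\e$.
\end{pro}

{\bf Proof:} We use Nagumo's weighted estimates (cf.\ [W]) and keep track of $\e$.
Take $s=x/\beta(y)$ and $y$ as coordinates. Then $\partial_x$ becomes
$\beta^{-1}\partial_s$ and $\partial_y$ becomes
$\partial_y-s\beta'\beta^{-1}\partial_s$. The matrix multiplying $U_s$ in
(\ref{eq:2.5}) differs by $O(\e)$ from $\beta^{-1}$ times the identity, so it can be
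inverted. For $V=U-U^0$ we obtain
\begin{equation}\label{eq:2.9}
V_s=\e\big(A(s,y,V)V_y+F(s,y,V)\big),\qquad V(0,y)=0.
\end{equation}
The coefficients depend on $\e$. However, $B$, $\beta$ and the second component of
$U^0$ stay away from zero. Hence there are $\rho\in(0,1]$ and $C_0$, independent of
small $\e$, such that $A$, $F$ and their first derivatives in $V$ are holomorphic and
bounded in norm by $C_0$ on the complex set
$$
\dist(s,[0,1])<\rho,\qquad \dist(y,I)<\rho,\qquad |V|\leq\rho.
$$
For a ring $\dist(y,I)$ means $|\mbox{Im}\,y|$, and all functions are $l$-periodic.

Put
$$
d(s,y)=\rho-\frac{\rho|s|}{2}-\dist(y,I),\qquad
G=\{(s,y):\ \dist(s,[0,1])<\rho,\ d>0\}.
$$
The open set $G$ contains $[0,1]\times I$, and $d\leq1$ on it. With each point $(s,y)$
it contains the segment joining $(0,y)$ to $(s,y)$. For a holomorphic $f$ and
$\nu\geq0$, the Cauchy inequality on the disc of radius $d/2$ in the $y$-plane shows that
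\begin{equation}\label{eq:2.10}
|f|\leq d^{-\nu}\ \mbox{ on }G\quad\mbox{implies}\quad
|f_y|\leq2^{\nu+1}d^{-\nu-1}\ \mbox{ on }G.
\end{equation}
The integrals of $d^{-1/2}$, $d^{-3/2}$ and $d^{-2}$ along the above segment are at most
\begin{equation}\label{eq:2.11}
\frac4\rho,\qquad \frac4\rho\,d(s,y)^{-1/2},\qquad \frac2\rho\,d(s,y)^{-1},
\end{equation}
respectively.

Let $\mathcal B$ be the set of holomorphic $V$ on $G$ with $|V|\leq\rho$ and
$|V_y|\leq d^{-1/2}$. It is complete for the norm $\|V\|=\sup_Gd\,|V|$. Define
$$
\mathcal TV(s,y)=\e\int_0^sf[V](s',y)\,ds',\qquad f[V]=A(s,y,V)V_y+F(s,y,V).
$$
For $V\in\mathcal B$ we have $|f[V]|\leq2C_0d^{-1/2}$, and so
$|f[V]_y|\leq6C_0d^{-3/2}$ by (\ref{eq:2.10}). Therefore
\begin{equation}\label{eq:2.12}
|\mathcal TV|\leq\frac{8C_0\e}{\rho},\qquad
|(\mathcal TV)_y|\leq\frac{24C_0\e}{\rho}\,d^{-1/2}.
\end{equation}
For $V,\tilde V\in\mathcal B$ we also have
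$$
|f[V]-f[\tilde V]|\leq C_0|V_y-\tilde V_y|+2C_0d^{-1/2}|V-\tilde V|
\leq6C_0d^{-2}\|V-\tilde V\|.
$$
Hence $\|\mathcal TV-\mathcal T\tilde V\|\leq12C_0\e\rho^{-1}\|V-\tilde V\|$. If
$\e<\rho^2/(24C_0)$, then $\mathcal T$ is a contraction of $\mathcal B$. Its fixed
point solves (\ref{eq:2.9}). It is real at real points, as are the iterates of $0$. The
first bound in (\ref{eq:2.12}) and the Cauchy inequalities give (\ref{eq:2.8}).
\qed

For $K<0$ analyticity is not needed. The following is a form of Poznyak's result [P1].
We include the proof because we need the bound (\ref{eq:2.8}).

\begin{pro}\label{pro:2.2}
Let $\beta$ be constant, let $B$ be smooth, and let $K<0$. Then the conclusion of
Proposition \ref{pro:2.1} holds with a smooth $U$.
\end{pro}

{\bf Proof:} We may assume that $B$ and $U^0$ are periodic in $y$. Indeed, for a strip
we can modify them outside a neighborhood of $I$ by convex combinations with weights
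depending on $y$. This preserves $B>0$, $B_{xx}>0$ and $H(0,y)>0$.

The function $V=U-U^0$ satisfies $V_x=\e(AV_y+F)$ and $V(0,y)=0$, where now
$$
A=\begin{pmatrix}2mB^{-2}H^{-1}&b\\ B^{-2}&0\end{pmatrix},\qquad
b=\frac{-KB^2-m^2B^{-2}}{H^2}.
$$
For small $|V|$ and $\e$, the functions $A$ and $F$ of $(x,y,V)$ are bounded with all
derivatives, uniformly in $\e$, and $b$ has a positive lower bound. So
$\Sigma=\mbox{diag}(B^{-2},b)$ is positive definite and $\Sigma A$ is symmetric.

A symmetrizable hyperbolic system has a smooth local solution. This solution continues
as long as its $C^1$ norm stays bounded and its values stay in a compact part of the
region of symmetrizability (cf.\ [Ta], Chapter 16). Let
$$
\mathcal E(x)=\sum_{j=0}^4\int\Sigma\,\partial_y^jV\cdot\partial_y^jV\,dy.
$$
While $\|V(x,\cdot)\|_{H^4}$ is below a small fixed constant, the usual integration by
parts gives $|\mathcal E'|\leq C(\mathcal E+\e^2)$, with $C$ independent of $\e$. Since
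$\mathcal E(0)=0$, Gronwall's inequality yields $\|V(x,\cdot)\|_{H^4}\leq C\e$. Thus for
small $\e$ the solution exists on a fixed neighborhood of $[0,\beta]$. The Sobolev
inequality and the equation give (\ref{eq:2.8}).
\qed

\section{Closing the ring and embedding the strip.}

In this section $U$ is the solution given by Proposition \ref{pro:2.1} or
\ref{pro:2.2}.

Consider first a ring. Take $\e=l/(2\pi j)$ with a large integer $j$, and let $X$ be the
immersion of the universal cover of $\Omega$ determined by $U$. Put
$$
\gamma(y)=\e\Big(\cos\frac y\e,\ \sin\frac y\e,\ 0\Big),\qquad
n=\e\gamma'',\qquad E=(0,0,1),
$$
and consider the frame
\begin{equation}\label{eq:3.1}
e_1=\cos\psi\,E-\sin\psi\,n,\qquad e_2=\gamma',\qquad N=\cos\psi\,n+\sin\psi\,E.
\end{equation}
Since $n'=-\gamma'/\e$ and $\sin\psi=\e B_x(0,y)$, we have
$$
e_1'=B_xe_2-\psi'N,\qquad e_2'=-B_xe_1+\e^{-1}\cos\psi\,N.
$$
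By (\ref{eq:2.7}) these are the equations (\ref{eq:2.2}) along $x=0$. After a rigid
motion, therefore, $X(0,y)=\gamma(y)$ and the frame of $X$ along $x=0$ is
(\ref{eq:3.1}). Both are $l$-periodic, and so are $B,a,c,h$. Uniqueness in Bonnet's
theorem gives $X(x,y+l)=X(x,y)$. Hence $X$ is an isometric immersion of the ring.

Now let $\Omega$ be a strip. Choose $L$ such that
\begin{equation}\label{eq:3.2}
|\log B(x,y)-\log B(x',y')|\leq L\big(|x-x'|+|y-y'|\big)
\end{equation}
on a neighborhood of $\Omega$, and put $\Lambda=L+1$. Shrink $\Omega'$ to a domain
$\{-\delta<y<l+\delta,\ -\delta<x<\beta(y)+\delta\}$ inside this neighborhood. Let $X$
be the immersion of $\Omega'$ determined by $U$, and put $R=Be^{-\Lambda y}$.

\begin{pro}\label{pro:3.1}
After a translation of $X$ there is a constant unit vector $E$ such that, uniformly on
$\Omega'$,
\begin{equation}\label{eq:3.3}
e_1\cdot E=1+O(\e^2),\qquad e_2\cdot E=O(\e^2),\qquad N\cdot E=O(\e),
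\end{equation}
\begin{equation}\label{eq:3.4}
X=xE-\e RN+O(\e^2).
\end{equation}
\end{pro}

{\bf Proof:} By (\ref{eq:2.4}), (\ref{eq:2.6}) and (\ref{eq:2.8}) we have, in $C^2$,
\begin{equation}\label{eq:3.5}
c=O(\e),\qquad \frac1h=\e e^{-\Lambda y}+O(\e^2),\qquad a=-\frac{B_{xx}}h+O(\e^3).
\end{equation}
In particular $(1/h)_x=O(\e^2)$. Put $\varphi=B_x/h$ and $r=B/h$. Both are $O(\e)$ in
$C^2$. Define
$$
W=e_1+\varphi N-\frac{Bc+\varphi_y}{h}\,e_2,\qquad
Y=X+rN-\frac{r_y}{h}\,e_2.
$$
The coefficients of $e_2$ here are $O(\e^2)$ in $C^1$. Using (\ref{eq:2.2}) and
(\ref{eq:3.5}) we get
\begin{align*}
W_y&=(B_x-\varphi h)e_2+\big(Bc+\varphi_y-(Bc+\varphi_y)\big)N+O(\e^2)=O(\e^2),\\
W_x&=(a+\varphi_x)N+O(\e^2)=O(\e^2).
\end{align*}
Since $|W|=1+O(\e^2)$, there is a constant unit vector $E$ with
$e_1+\varphi N=E+O(\e^2)$. This proves (\ref{eq:3.3}). In the same way
\begin{align*}
Y_y&=(B-rh)e_2+(r_y-r_y)N+O(\e^2)=O(\e^2),\\
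Y_x&=e_1+r_xN+O(\e^2)=e_1+\varphi N+O(\e^2)=E+O(\e^2).
\end{align*}
So $Y=xE+O(\e^2)$ after a translation. Since $r=\e R+O(\e^2)$, we obtain (\ref{eq:3.4}).
\qed

\begin{pro}\label{pro:3.2}
For small $\e$ the map $X$ is one-to-one on $\Omega$.
\end{pro}

{\bf Proof:} Put $z=X\cdot E$. By (\ref{eq:3.3}) and (\ref{eq:3.4}),
$$
z=x+O(\e^2),\qquad |X-zE|=\e R+O(\e^2).
$$
Suppose $X(P)=X(P')$, where $P=(x,y)$ and $P'=(x',y')$ lie in $\Omega$. Then
$|x-x'|=O(\e^2)$ and $|\log R(P)-\log R(P')|=O(\e)$. On the other hand, (\ref{eq:3.2})
and the choice of $\Lambda$ give
$$
|\log R(P)-\log R(P')|\geq|y-y'|-L|x-x'|.
$$
Therefore $|y-y'|=O(\e)$.

A $y$-interval of length $O(\e)$ may still contain several turns of the tube. To separate
them we study the plane section $z=z(P)$. By (\ref{eq:2.2}) and (\ref{eq:3.3}) we have
$z_x=1+O(\e^2)$ and $z_y=O(\e^2)$, and the second derivatives of $z$ are $O(1)$. So, in a
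square of fixed size about $P$ contained in $\Omega'$, this section is a graph
$x=\xi(y)$ with
$$
\xi'=O(\e^2),\qquad \xi''=O(1).
$$
The graph contains $P$ and $P'$. By Meusnier's formula its image is a plane curve of
curvature
\begin{equation}\label{eq:3.6}
\kappa=\frac{a\xi'^2+2Bc\,\xi'+Bh}{(\xi'^2+B^2)\sqrt{1-(N\cdot E)^2}}>0.
\end{equation}
Again by (\ref{eq:2.2}) and (\ref{eq:3.3}), the function $N\cdot E$ and its first
derivatives are $O(\e)$. Hence, along the graph, $\kappa=(h/B)(1+O(\e))$ with the error
estimated in $C^1$. Therefore
$$
\frac{d}{dy}\log\kappa=\Lambda-\partial_y\log B+O(\e)\geq\frac12.
$$
By the Tait--Kneser theorem, a plane arc with nonvanishing strictly monotone curvature has
pairwise disjoint osculating circles, and so has no self-intersections (cf.\ [GTT]).
Thus $P=P'$.
\qed

This completes the proof of Theorem \ref{theo:1.1}. We have also obtained the following
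result.

\begin{theorem}\label{theo:3.1}
Let $\beta$ be constant, let $B$ be smooth, and let $K<0$. Then a strip has a smooth
isometric embedding in $\R^3$, and a ring has a smooth isometric immersion in $\R^3$.
\end{theorem}

{\bf Example 3.1} Let $\Omega$ be a ring with $B=B(x)$. The solution of (\ref{eq:2.5}),
(\ref{eq:2.7}) is $m=0$, $H=\sqrt{1-\e^2B'^2}$, and we recover the classical multiply
covered surface of revolution
$$
X=\Big(\e B\cos\frac y\e,\ \e B\sin\frac y\e,\ \int_0^xH\,dx'\Big).
$$

\section{Simple discs and surfaces of negative curvature.}

{\bf Proof of Theorem \ref{theo:1.2}:} a) Extend the metric analytically beyond $D$.
Simplicity is preserved under small enlargements of the domain (cf.\ [PSU], \S3.8). So $D$
lies in the interior of a simple disc $D_1$ with an analytic metric.

Take $p\in\partial D_1$. Polar coordinates at $p$ identify the interior of $D_1$ with a set
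$\{|\theta|<\pi/2,\ 0<r<\tau(\theta)\}$, where $\tau$ is continuous. Let $J$ be a compact
subinterval of $(-\pi/2,\pi/2)$ whose interior contains all values of $\theta$ on $D$. On
$D$ both $r$ and $\tau(\theta)-r$ have positive lower bounds. Approximating $\tau$ from
below, we find $\delta>0$ and a polynomial $b(\theta)$ such that $\delta<b<\tau$ on $J$ and
$D$ lies in the interior of
\begin{equation}\label{eq:4.1}
\{\theta\in J,\ \delta\leq r\leq b(\theta)\}.
\end{equation}
Put $x=r-\delta$, and let $y$ be the arc length on the curve $r=\delta$. By the Gauss lemma,
(\ref{eq:4.1}) is an analytic geodesic strip, and Theorem \ref{theo:1.1} applies.

b) The complement of $p$ and its cut locus is $\{0<r<\tau(\theta)\}$, where $\tau$ is
continuous on the circle with values in $(0,+\infty]$. Replace $\tau$ by its minimum with a
large constant and argue as above, with a trigonometric polynomial $b$. We get an analytic
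geodesic ring containing $Q$ in its interior. If $Q$ misses one value of $\theta$, we get
a strip.

c) All geodesics are minimizing and all cut loci are empty. Let the domain lie in a ball,
and take $p$ outside this ball. The geodesic from the center to $p$, continued beyond $p$,
does not return to the ball. So b) applies.
\qed

{\bf Remark 4.1} A cut locus has measure zero. So the strips in b) show that every closed
connected analytic surface contains a disc, with complement of arbitrarily small area, that
has an analytic isometric embedding in $\R^3$. Also, simple metrics form an open set in the
$C^\infty$ topology. By a), the embeddable metrics are dense in this set, although by [O1]
they do not fill it.

\medskip

{\bf Proof of Theorem \ref{theo:1.3} a):} We first extend $S$ to a complete surface with
$K<0$. Extend $g$ slightly beyond $\partial S$. Outside each boundary component we have
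$g=dt^2+f^2(t,\sigma)\,d\sigma^2$ for $0\leq t\leq2\delta$, where $f>0$ and $f_{tt}>0$.

Take a smooth $\chi(t)\geq0$ that equals $1$ on $[0,\delta]$ and vanishes for
$t\geq3\delta/2$. Take a smooth $\zeta(t)$ that vanishes on $[0,\delta/2]$ and is positive
for $t>\delta/2$. Define $\tilde f$ for all $t\geq0$ by
$$
\tilde f_{tt}=\chi f_{tt}+C_1\zeta,
$$
with the same Cauchy data as $f$ at $t=0$. Then $\tilde f=f$ near $t=0$, $\tilde f\geq f$ on
$[0,\delta]$, and $\tilde f_{tt}>0$ everywhere. For large $C_1$ we also have $\tilde f_t>0$
for $t\geq\delta$. Thus $dt^2+\tilde f^2d\sigma^2$ gives a complete extension $M$ with
$K<0$, in which the circles $t=\mbox{const}\geq\delta$ are strictly convex.

If $S$ is a disc, then $M$ is a Hadamard plane. As in c) above, $S$ lies in a rectangle in
polar coordinates. This is a strip with constant $\beta$.

If $S$ is an annulus, we minimize length in the compact convex part $t\leq\delta$ and get a
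closed geodesic that generates $\pi_1(M)$. The normal exponential map of its lift is a
diffeomorphism onto the universal cover of $M$. The deck transformations preserve the two
sides of the lift, since $M$ is orientable. So Fermi coordinates identify $M$ with the
product of a line and a circle. In these coordinates $S$ lies between two equidistant curves
of the geodesic, that is, in a ring with constant $\beta$.

In both cases Theorem \ref{theo:3.1} applies.
\qed

\section{Hyperbolic surfaces that cannot be immersed.}

We recall the facts used in Hilbert's theorem (cf.\ [dC], \S5-11). Suppose that the ball of
radius $2R+1$ about $p$ in the hyperbolic plane $\Hy^2$ is smoothly and isometrically
immersed in $\R^3$. The two unit asymptotic vector fields commute. Their flows define a map
$F:[-R,R]^2\to\Hy^2$ with $F(0,0)=p$, which we call the asymptotic chart at $p$. It need not
be one-to-one. The field $F_u$ is parallel along the $v$-lines, and $F_v$ is parallel along
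the $u$-lines. The angle $\omega$ between them satisfies
\begin{equation}\label{eq:5.1}
\omega_{uv}=\sin\omega,\qquad 0<\omega<\pi.
\end{equation}
Integrating (\ref{eq:5.1}) gives the Hazzidakis bound $\iint\sin\omega\,du\,dv<2\pi$. We
need the following quantitative form of Hilbert's argument.

\begin{pro}\label{pro:5.1}
For solutions of (\ref{eq:5.1}) on $[-R,R]^2$, the quantity
$\eta=\iint_{[-2,2]^2}\sin\omega\,du\,dv$ tends to zero uniformly as $R\to\infty$.
\end{pro}

{\bf Proof:} By the Hazzidakis bound there are $v^+\in[2,R]$ and $v^-\in[-R,-2]$ with
$$
\int_{-2}^2\sin\omega(u,v^\pm)\,du\leq\frac{2\pi}{R-2}.
$$
Fix a small $\delta>0$. Let $Z$ be the set of $u\in[-2,2]$ for which at least one of
$\omega(u,v^\pm)$ lies in $[\delta,\pi-\delta]$. Its measure is at most
$4\pi/((R-2)\sin\delta)$.

The function $\Phi(u)=\omega(u,v^+)-\omega(u,v^-)$ is increasing, and
$\Phi'(u)\geq\int_{-2}^2\sin\omega(u,v)\,dv$. For $u\notin Z$ its values lie in
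$(-\pi,-\pi+2\delta)\cup(-\delta,\delta)\cup(\pi-2\delta,\pi)$. So the integral of $\Phi'$
over $[-2,2]\setminus Z$ is at most $6\delta$. Therefore
$$
\eta\leq6\delta+\frac{16\pi}{(R-2)\sin\delta}.
$$
Let $R\to\infty$ and then $\delta\to0$.
\qed

Let $M=\Hy^2/\Gamma$ be a complete hyperbolic surface, not necessarily orientable. Assume that
\begin{equation}\label{eq:5.2}
\mbox{every compact domain of $M$ has a smooth isometric immersion in $\R^3$.}
\end{equation}
Lifting these immersions, we get $\Gamma$-invariant isometric immersions $X_k$ of open sets
that exhaust $\Hy^2$. After translations and a passage to a subsequence, they converge
locally uniformly to a map
\begin{equation}\label{eq:5.3}
X:\Hy^2\to\R^3,\qquad |X(p)-X(p')|\leq\dist(p,p'),\qquad
X\circ\gamma=X\ \mbox{ for }\gamma\in\Gamma.
\end{equation}

\begin{pro}\label{pro:5.2}
Let $p_k\to p$, and let $F_k$ be the asymptotic chart of $X_k$ at $p_k$. There are a
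subsequence and a geodesic $\lambda$ through $p$ with the following properties. The curves
$F_k(u,0)$ and $F_k(0,v)$, $|u|,|v|\leq2$, lie within distance $o(1)$ of $\lambda$. One of
them converges uniformly to a unit speed segment of $\lambda$ on which $X$ is an isometry.
\end{pro}

{\bf Proof:} Transport $F_{ku}(0,0)$ parallelly along the two curves, and measure angles
from it in the direction of $F_{kv}$. The velocities of the two curves make the angles
$$
\alpha_k(u)=\omega_k(0,0)-\omega_k(u,0),\qquad \theta_k(v)=\omega_k(0,v).
$$
By (\ref{eq:5.1}) we have $|\theta_k(v)-\alpha_k(u)-\omega_k(u,v)|\leq\eta_k$ on $[-2,2]^2$,
and $\eta_k\to0$ by Proposition \ref{pro:5.1}. Consequently
\begin{equation}\label{eq:5.4}
\iint_{[-2,2]^2}|\sin(\theta_k-\alpha_k)|\,du\,dv\to0,\qquad
\osc\alpha_k+\osc\theta_k\leq\pi+2\eta_k.
\end{equation}
Passing to a subsequence, assume that $\osc\alpha_k\leq\pi/2+\eta_k$. The other case is
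symmetric.

Choose $v_k$ such that $\int|\sin(\theta_k(v_k)-\alpha_k(u))|\,du\to0$. For large $k$ exactly
one point $c_k$ of $\theta_k(v_k)+\pi\Z$ lies within $\pi/8$ of the range of $\alpha_k$. It
follows, using (\ref{eq:5.4}) again, that
\begin{equation}\label{eq:5.5}
\alpha_k-c_k\to0,\qquad \sin(\theta_k-c_k)\to0\qquad\mbox{in }L^1(-2,2).
\end{equation}
Let $T_k$ be the unit vector at $p_k$ with angle $c_k$. We may assume that $T_k$ converges.
Let $\lambda$ be the geodesic with the limit as initial velocity.

In the parallel orthonormal frames with first vector $T_k$, the velocity of the first curve
tends to $(1,0)$ in $L^1$. The second component of the velocity of the second curve tends to
$0$ in $L^1$. In the hyperboloid model, a curve and its parallel frame satisfy a linear
system of ordinary differential equations whose coefficients are these components. By
Gronwall's inequality, $F_k(u,0)\to\lambda(u)$ uniformly and $F_k(0,v)$ stays within $o(1)$
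of $\lambda$.

Finally, let $T_k(u)$ be the parallel field along the first curve. Since $F_{ku}$ is a unit
asymptotic vector and $K=-1$,
$$
\Big|\frac{d}{du}\,dX_k(T_k(u))\Big|=|II(F_{ku},T_k(u))|=|\sin(\alpha_k-c_k)|.
$$
By (\ref{eq:5.5}), the derivative of $X_k(F_k(u,0))$ differs from the constant unit vector
$dX_k(T_k(0))$ by $o(1)$ in $L^1$. So $X(\lambda(u))$ is a straight segment with unit speed.
\qed

\begin{pro}\label{pro:5.3}
Under the assumption (\ref{eq:5.2}), $\Hy^2$ has a continuous $\Gamma$-invariant foliation by
complete geodesics, and $X$ maps each leaf isometrically onto a straight line.
\end{pro}

{\bf Proof:} Apply Proposition \ref{pro:5.2} at the points of a countable dense set and pass
to a diagonal subsequence. Let $\mathcal S$ be the set of unit speed geodesic segments
$\sigma:[-1,1]\to\Hy^2$ with two properties: $X$ is an isometry on $\sigma$, and $\sigma$ is
a uniform limit, along this whole subsequence, of unit speed asymptotic arcs $\sigma_k$ of
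$X_k$. The set $\mathcal S$ is closed and $\Gamma$-invariant, and its midpoints are dense.
Hence every point is the midpoint of a segment in $\mathcal S$.

Suppose $\sigma,\sigma'\in\mathcal S$ cross transversally at an interior point. Then
$\sigma_k$ and $\sigma_k'$ meet at a point $p_k$ for large $k$. Both arcs lie in the union of
the two coordinate curves $|u|,|v|\leq2$ of the asymptotic chart at $p_k$. Apply Proposition
\ref{pro:5.2} to a convergent subsequence of the $p_k$. It shows that $\sigma$ and $\sigma'$
lie on one geodesic, which is a contradiction.

Thus $\mathcal S$ defines exactly one direction at each point. This direction is continuous
because $\mathcal S$ is closed, and each segment of $\mathcal S$ is tangent to it at all
interior points. A complete geodesic tangent to it at one point is therefore covered by
overlapping segments of $\mathcal S$. These geodesics are the leaves.
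\qed

\begin{theorem}\label{theo:5.1}
Suppose that $M=\Hy^2/\Gamma$ satisfies (\ref{eq:5.2}) and contains a closed geodesic. Then
$\Gamma$ is cyclic. If $M$ is a M\"obius band whose central geodesic has length $\ell$, then
\begin{equation}\label{eq:5.6}
\sinh\frac\ell2\geq1.
\end{equation}
\end{theorem}

{\bf Proof:} The group $\Gamma$ contains a hyperbolic translation $\gamma$. Let $\mathcal A$
be its axis. By (\ref{eq:5.3}), $X$ is periodic on $\mathcal A$, so $\mathcal A$ is not a
leaf. Hence every leaf that meets $\mathcal A$ crosses it transversally, and the union $O$
of these leaves is open.

Fix such a leaf $\lambda$. The leaves $\gamma^j\lambda$ shrink to the two ideal endpoints of
$\mathcal A$ as $j\to\pm\infty$. So any point has a neighborhood lying between
$\gamma^{-j}\lambda$ and $\gamma^j\lambda$ for some $j$. Leaves through this neighborhood can
meet $\mathcal A$ only in a fixed compact segment. Hence $O$ is also closed, and every leaf
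crosses $\mathcal A$.

By invariance, every leaf also crosses $\gamma'\mathcal A$, for each $\gamma'\in\Gamma$.
Applying this to the leaves $\gamma^j\lambda$, we see that $\gamma'\mathcal A$ has the same
endpoints as $\mathcal A$. So $\Gamma$ acts freely and discretely on the line $\mathcal A$,
and it is cyclic.

Now let $\Gamma$ be generated by a glide reflection $\gamma_0$ of length $\ell$ along
$\mathcal A$. Parametrize $\lambda$ by arc length with $\lambda(0)=p\in\mathcal A$. Let $\mu$
be the perpendicular bisector of the segment $[p,\gamma_0p]$, and let $s$ be the reflection
in $\mu$. Then $\gamma_0$ is the half-turn about $p$ followed by $s$. Therefore
$$
\gamma_0\lambda(-t)=s\lambda(t).
$$
So $s\lambda$ is a leaf. It differs from $\lambda$, because it crosses $\mathcal A$ at
$\gamma_0p$. Hence $\lambda$ does not meet $\mu$. Put $d(t)=\dist(\lambda(t),\mu)$. By
Proposition \ref{pro:5.3} and (\ref{eq:5.3}),
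$$
2|t|=|X(\lambda(t))-X(\lambda(-t))|=|X(\lambda(t))-X(s\lambda(t))|\leq2d(t).
$$
Since $\lambda$ stays on one side of $\mu$, the function $\sinh d(t)$ is a linear combination
of $\cosh t$ and $\sinh t$. Also $d(0)=\ell/2$. Thus, for $t>0$,
$$
2\sinh t\leq\sinh d(t)+\sinh d(-t)=2\sinh\frac\ell2\,\cosh t.
$$
Letting $t\to\infty$ we get (\ref{eq:5.6}).
\qed

{\bf Proof of Theorem \ref{theo:1.3} b):} Either $S$ is a M\"obius band or its Euler
characteristic is negative. In the first case let $M$ be the complete hyperbolic M\"obius
band with $\ell=1$. Then (\ref{eq:5.6}) fails. In the second case give $S$ a hyperbolic
metric with geodesic boundary, and obtain $M$ by attaching funnels. Then $M$ contains a
closed geodesic and $\pi_1(M)$ is not cyclic.

By Theorem \ref{theo:5.1}, (\ref{eq:5.2}) fails in both cases. The closed $R$-neighborhoods
of the central geodesic, or of the original surface $S$, exhaust $M$. They are diffeomorphic
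to $S$ and have strictly convex boundary. For large $R$ they have no smooth isometric
immersion in $\R^3$.
\qed

{\bf Remark 5.1} These metrics are analytic and have no conjugate points. So a convex
boundary and the absence of conjugate points are not enough in Theorem \ref{theo:1.2} a) if
the disc is replaced by an arbitrary surface. The M\"obius band above is even swept out by
geodesics orthogonal to a closed curve. Its double cover is a geodesic ring, which can be
immersed by Theorem \ref{theo:1.1}.

\end{document}
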